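\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bbe}{\boldsymbol{\beta}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tp}{\mathrm{t}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
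\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\hgt}{ht}

\title[Hyperelliptic curves with prescribed coefficients]{Hyperelliptic curves with prescribed coefficients and the circle method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the curves $y^2=x^{2g+1}+c_2x^{2g-1}+\dots+c_{2g+1}$ over $\QQ$ for which $c_2,\dots,c_k$ take prescribed values. When $g\geq 4k^2(k+1)+k$, we show that the $2$-Selmer groups of their Jacobians have average size at most $3$, uniformly in these values. In particular, the average rank is at most $3/2$. The proof combines the orbit parametrisation of Bhargava and Gross with a new Weyl inequality for the characteristic polynomial of a symmetric matrix.
\end{abstract}

\maketitle
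\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Ranks in thin families}
Let $g\geq 1$ be an integer and put $n=2g+1$. A hyperelliptic curve of genus $g$ over $\QQ$ with a rational Weierstrass point has a model $y^2=f(x)$, where
\begin{equation}\label{eq:f}
f(x)=x^n+c_2x^{n-2}+\dots+c_n\in\ZZ[x]
\end{equation}
has discriminant $\Delta(f)\neq 0$. We write $J_f$ for the Jacobian and order the models by the height $\hgt(f)=\max_j|c_j|^{1/j}$. Our concern is the average rank of $J_f(\QQ)$ when some of the coefficients are not free to vary.

For the full family, Bhargava and Gross \cite[Thm.~1.1]{BG} have shown that the $2$-Selmer group $\Sel_2(J_f)$ has average size $3$, so that the average rank is at most $3/2$. Their result survives the imposition of finitely many congruence conditions, and the upper bound has been carried over to global fields by Bhargava, Shankar and Wang \cite{BSW}. There are analogues for other families that possess an orbit parametrisation of their own, such as those in \cite{Laga,SW}. In all of this work one counts lattice points in a vector space.

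Much less is known about subfamilies of positive codimension, for which the lattice points must lie on a subvariety. Ruth \cite{Ruth} introduced the circle method into this problem in order to treat the curves $y^2=x^3+c_3$. Alp\"oge \cite{Alpoge} developed this into a method for imposing one quadratic condition, and Alp\"oge, Bhargava and Shnidman \cite{ABS} applied it to cubic twists. The coefficient $c_j$ is an invariant of degree $j$, however, so that prescribing several coefficients leads to a system of equations of high degree. We know of no earlier bound for the average rank in a family with $g\geq 2$ in which $c_3$ is fixed, for example. Our main result supplies such a bound in arbitrary codimension, once the genus is large enough.

For $k\geq 2$ and $\ba=(0,a_2,\dots,a_k)\in\ZZ^k$, let $\cF_\ba(X)$ be the set of polynomials \eqref{eq:f} with $\Delta(f)\neq0$ and $\hgt(f)\leq X$, for which $c_j=a_j$ when $2\leq j\leq k$.

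\begin{theorem}\label{t:main}
Let $k\geq 2$ and assume that
\begin{equation}\label{eq:g}
g\geq 4k^2(k+1)+k.
\end{equation}
For any $\ve>0$ there exists $X_0=X_0(g,\ve)$ such that
$$
\sum_{f\in\cF_\ba(X)}\#\Sel_2(J_f)\leq(3+\ve)\,\#\cF_\ba(X),
$$
for every $X\geq X_0$ and every $\ba$.
\end{theorem}

Since the estimate is uniform in $\ba$, we may subject the leading coefficients to any condition whatsoever. For instance, they can be required to vanish, to be powers of $2$, or to lie on a given algebraic variety.

\begin{corollary}\label{c:main}
Assume \eqref{eq:g} and let $\mathscr A\subset\ZZ^{k-1}$ be any non-empty set. Order by height the separable polynomials \eqref{eq:f} with $(c_2,\dots,c_k)\in\mathscr A$. Then the limit superior of the average of $\#\Sel_2(J_f)$ is at most $3$, and that of the average rank of $J_f(\QQ)$ is at most $3/2$. Moreover, Chabauty's condition $\operatorname{rank}J_f(\QQ)<g$ holds for a set of lower density at least $1-2/(2^g-1)$.
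\end{corollary}

The case $\mathscr A=\ZZ^{k-1}$ shows that the constant $3$ cannot be reduced, by \cite{BG}. We do not prove the matching lower bound for an individual $\ba$, which would call for a further sieve at large primes. Nor does \eqref{eq:g} include the elliptic curves studied in \cite{Alpoge,ABS,Ruth}.

\subsection*{Symmetric matrices with prescribed invariants}
Let $V$ be the space of symmetric $n\times n$ matrices, and let $A\in V(\ZZ)$ have $1$'s on the anti-diagonal and $0$'s elsewhere. For $B\in V$ we put
$$
f_B(x)=(-1)^g\det(xA-B)=x^n+c_1(B)x^{n-1}+\dots+c_n(B)
$$
and $\bc(B)=(c_1(B),\dots,c_k(B))$. Throughout the paper we write
$$
N=\dim V=\frac{n(n+1)}2,\qquad K=\frac{k(k+1)}2,\qquad \kappa=k^2(k+1).
$$
The analytic heart of our work is the following asymptotic formula.

\begin{theorem}\label{t:HL}
Assume \eqref{eq:g}. Let $\omega\in C_c^\infty(V(\RR))$, let $B_1\in V(\ZZ)$ and let $r\geq1$ be an integer. Then
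$$
\sum_{\substack{B\in B_1+rV(\ZZ)\\ \bc(B)=\ba}}\omega(B/X)
=X^{N-K}\left(\mathfrak S(\ba)\,\mathfrak I\Big(\frac{a_1}{X},\dots,\frac{a_k}{X^k}\Big)+o(1)\right)
$$
as $X\to\infty$, uniformly in $\ba\in\ZZ^k$. The singular series $\mathfrak S$ and the singular integral $\mathfrak I$ are given by \eqref{eq:SI}, and both converge absolutely.
\end{theorem}

For comparison, the general theorems of Birch \cite{Birch} and of Browning and Heath-Brown \cite{BHB} apply Cauchy's inequality $k-1$ times, and so they need $n$ to grow exponentially with $k$. We difference only once. The determinant of a symmetric matrix is quadratic in any one row, a fact which is also exploited by Costello, Tao and Vu \cite{CTV}. A single differencing therefore produces a system of Diophantine inequalities. We lower the degree of this system repeatedly, at no further cost in the exponent, by alternating Davenport's shrinking lemma with an identity for bordered determinants.

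This is carried out in Section \ref{s:circle}. In Section \ref{s:cusp} we treat the cusp of the fundamental domain, where the estimates of \cite{BG} save a power of $X$ that is far smaller than the $X^K$ we require. The proof of Theorem \ref{t:main} is completed in Section \ref{s:final}.

\section{Background on symmetric matrices and Selmer groups}

\subsection{Notation}
We assume \eqref{eq:g} from now on, so that $n-k>8\kappa$ and $g>4\kappa\geq 4K$. Implied constants may depend on $n$. We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the distance to the nearest integer, $e(z)=e^{2\pi iz}$ and $\TT=\RR/\ZZ$.

Rows and columns are indexed by $-g,\dots,g$, and $e_{-g},\dots,e_g$ is the standard basis. Thus $Ae_i=e_{-i}$. To $B=(b_{ij})\in V$ we associate the matrix $T=BA$, which has characteristic polynomial $f_B$ and satisfies
\begin{equation}\label{eq:T}
T_{il}=b_{i,-l}=T_{-l,-i}.
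\end{equation}
We put $\Delta(B)=\Delta(f_B)$ and $\hgt(B)=\hgt(f_B)$, and we let $V_0\subset V$ be the hyperplane $c_1=0$. The group $G=\mathrm{SO}(A)$ acts on $V$ by $\gamma\cdot B=\gamma B\gamma^\tp$, and this action preserves $f_B$.

\subsection{Orbits}
Let $F$ be a field of characteristic $0$ and let $B\in V_0(F)$, with $\Delta(B)\neq0$. We call $B$ \emph{distinguished} if $A$ and $B$ have a common totally isotropic subspace of dimension $g$ in $F^n$. We call $B$ \emph{soluble} if the quadratic forms $w^\tp Aw$ and $w^\tp Bw+z^2$ have a common totally isotropic subspace of dimension $g$ in $F^{n+1}$. The facts that we need from Bhargava and Gross \cite[Thm.~2.1 and \S\S4--9]{BG} are the following.

\begin{prop}\label{p:BG}
Let $f\in F[x]$ be a separable polynomial of the shape \eqref{eq:f}.
\begin{enumerate}
\item[(i)] The matrices with $f_B=f$ form a single orbit over $\overline F$, with stabiliser $J_f[2]$. The soluble $G(F)$-orbits among them are in bijection with $J_f(F)/2J_f(F)$, and exactly one of these is distinguished. There is no other distinguished orbit.
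\item[(ii)] If $F=\QQ$, the $G(\QQ)$-orbits with $f_B=f$ that are soluble over every completion are in bijection with $\Sel_2(J_f)$.
\item[(iii)] There is a power $d$ of $2$, depending at most on $g$, with the following property. Let $F=\QQ_p$ and suppose that $c_j\in d^{2j}\ZZ_p$ for all $j$. Then every soluble orbit with $f_B=f$ meets $V(\ZZ_p)$.
\item[(iv)] There is a bounded subset of $V_0(\RR)$ which meets every $G(\RR)$-orbit with $\Delta\neq0$ and height at most $2$.
\end{enumerate}
\end{prop}

The group $G$ acts properly on the locus $\Delta\neq 0$, since all orbits there are closed with finite stabiliser. Over a local field, solubility is a locally constant condition on this locus, because it asks for a point on the fibre of a smooth proper family. For every place $v$ we have the standard identity
\begin{equation}\label{eq:local}
\frac{\#\left(J_f(\QQ_v)/2J_f(\QQ_v)\right)}{\#J_f[2](\QQ_v)}=|2|_v^{-g}.
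\end{equation}

Fix an invariant volume form on $G$ over $\QQ$, and let $\d\gamma$ be the resulting Haar measure on $G(\QQ_v)$. Let $\cD$ be a fundamental domain for $G(\ZZ)\backslash G(\RR)$. The genus of the lattice defined by $A$ consists of one class, and $G$ has Tamagawa number $2$. Hence
\begin{equation}\label{eq:tam}
G(\mathbf A_{\mathrm f})=G(\widehat\ZZ)G(\QQ)\quad\text{and}\quad \vol(\cD)\prod_p\vol(G(\ZZ_p))=2,
\end{equation}
where $\mathbf A_{\mathrm f}$ is the ring of finite ad\`eles.

\subsection{Measures on the fibres}
Let $\Sigma\subset V$ be the locus on which $\bc$ fails to be a submersion. We have $\mathrm d\tr T^j=j\tr(T^{j-1}\mathrm dT)$, and the trace pairing is non-degenerate on $VA$. By Newton's identities, $B$ therefore lies in $\Sigma$ precisely when $I,T,\dots,T^{k-1}$ are linearly dependent. In this case $T$ has an eigenspace of dimension $s\geq n/k>8k^2$, so that $B-\lambda A$ has corank $s$ for some $\lambda$. Symmetric matrices of corank $s$ have codimension $s(s+1)/2$, whence
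\begin{equation}\label{eq:Sigma}
\dim\Sigma\leq N-32k^4<N-K-\kappa.
\end{equation}
Note that $\Delta$ vanishes on $\Sigma$. Given $\ba_v\in\QQ_v^k$ with first coordinate $0$, let $\lambda_v$ be the Leray measure $|\mathrm dB/\mathrm dc_1\cdots\mathrm dc_k|_v$ on $\{B\in V(\QQ_v)\setminus\Sigma:\bc(B)=\ba_v\}$. The next result is a fibrewise form of the change of variables formula in \cite{BG}.

\begin{lemma}\label{l:jac}
The locus $\Delta=0$ is null for $\lambda_v$. Moreover, there exists $\tau\in\QQ^*$, independent of $v$ and $\ba_v$, such that
$$
\int\phi\d\lambda_v=|\tau|_v\int_{\QQ_v^{n-k}}\frac1{\#J_f[2](\QQ_v)}\sum_B\int_{G(\QQ_v)}\phi(\gamma\cdot B)\d\gamma\d c_{k+1}\cdots\mathrm dc_n,
$$
for every measurable $\phi\geq0$. Here $f$ has coefficients $\ba_v,c_{k+1},\dots,c_n$, and $B$ runs over representatives for the $G(\QQ_v)$-orbits with $f_B=f$.
\end{lemma}

\begin{proof}
Over $\overline\QQ$ we may replace $A$ by the identity. The cone $c_1=\dots=c_n=0$ then meets the $n$-dimensional space of diagonal matrices only in the origin. Hence every fibre of $B\mapsto f_B$ has dimension $N-n$. As a polynomial in $c_n$, the discriminant has non-zero constant leading coefficient. Thus the locus $\bc=\ba_v$, $\Delta=0$ has dimension less than $N-k$, which gives the first claim.

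The map $B\mapsto f_B$ is smooth where $\Delta\neq0$, by the argument used above for $\Sigma$. The form $\mathrm dB/\mathrm dc_1\cdots\mathrm dc_n$ on the fibre over $f$ is $G$-invariant, and so it pulls back to $\tau(f)$ times our volume form on $G$. The function $\tau$ is an invertible regular function on $\Delta\neq0$. It is therefore a rational multiple of a power of $\Delta$. On the other hand, it is weighted homogeneous of degree $N-(1+\dots+n)=0$. Hence $\tau$ is constant, and the formula follows from Fubini's theorem and Proposition \ref{p:BG}(i).
\end{proof}

\subsection{Bordered determinants}
For $n\times m$ matrices $H$ and $H'$, we define
$$
D_B(H;H')=(-1)^{g+m}\det\begin{pmatrix}xA-B&H\\H'^{\,\tp}&0\end{pmatrix}
=f_B(x)\det\left(H'^{\,\tp}(xA-B)^{-1}H\right).
$$
This is symmetric in $H$ and $H'$, and it is multilinear and alternating in the columns of each. As a polynomial in $x$ it has degree at most $n-m$. The coefficient of $x^{n-j}$ is an integer polynomial, of degree $j-m$ in $B$ and of degree $2m$ in $(H,H')$. For $j=m$ this coefficient is $\det(H'^{\,\tp}AH)$. Given column vectors $h$ and $\xi$, we write $h\circ\xi=h\xi^\tp+\xi h^\tp$.

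\begin{lemma}\label{l:det}
Let $h,\xi,\eta$ be column vectors and let $s$ be a scalar. Then
\begin{align}
f_{B+shh^\tp}&=f_B-sD_B(h;h),\label{eq:d1}\\
f_{B+h\circ\xi}&=f_B-2D_B(h;\xi)-D_B(h,\xi;h,\xi),\label{eq:d2}\\
D_{B+h\circ\xi}(H,h;H,\eta)&=D_B(H,h;H,\eta)+D_B(H,h,\xi;H,h,\eta).\label{eq:d3}
\end{align}
\end{lemma}

\begin{proof}
Put $Z=xA-B$. The first two identities follow from
\begin{align*}
\det(Z-shh^\tp)&=(1-sh^\tp Z^{-1}h)\det Z,\\
\det(Z-h\circ\xi)&=\left((1-h^\tp Z^{-1}\xi)^2-(h^\tp Z^{-1}h)(\xi^\tp Z^{-1}\xi)\right)\det Z.
\end{align*}
For the third, put $H_1=(H,h)$ and $H_2=(H,\eta)$. Since $h$ is a column of $H_1$, column operations remove the term $h\xi^\tp$ from the bordered determinant on the left. What remains is
$$
\det\begin{pmatrix}Z-\xi h^\tp&H_1\\H_2^\tp&0\end{pmatrix}
=\det\begin{pmatrix}Z&H_1&\xi\\H_2^\tp&0&0\\h^\tp&0&1\end{pmatrix}.
$$
Separating the contribution of the corner entry, we see that the left hand side of \eqref{eq:d3} is $D_B(H_1;H_2)-D_B(H_1,\xi;H_2,h)$. We conclude by interchanging $\eta$ and $h$.
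\end{proof}

\subsection{Lattice points}
Given a real symmetric bilinear form $\Psi$ on $\RR^n$, let
$$
\cN(\Psi;P,\delta)=\#\{\xi\in\ZZ^n:|\xi|<P,\ \|\Psi(\xi,e_i)\|<\delta\text{ for all }i\}.
$$

\begin{lemma}\label{l:dav}
Let $0<\delta<1\leq P$.
\begin{enumerate}
\item[(i)] Let $\Lambda\geq1$ and $\theta_i\in\RR$. The number of $\xi\in\ZZ^n$ such that $|\xi|\leq\Lambda P$ and $\|\Psi(\xi,e_i)+\theta_i\|\leq5\delta$ for all $i$ is $O(\Lambda^n\cN(\Psi;P,\delta))$.
\item[(ii)] If $P\delta\leq1$ and $0<\vartheta\leq1$, then $\cN(\Psi;P,\delta)\ll\vartheta^{-n}\cN(\Psi;\vartheta P,\vartheta\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), divide the range for $\xi$ into cubes of side $P/2$, and the range for the values $\Psi(\xi,e_i)$ modulo $1$ into cubes of side $\delta/2$. This produces $O(\Lambda^n)$ cells, and the difference of two solutions in one cell is counted by $\cN(\Psi;P,\delta)$. Part (ii) is Davenport's shrinking lemma \cite[Lemma~12.6]{Dav}.
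\end{proof}

\section{Application of the circle method}\label{s:circle}

\subsection{A Weyl inequality}
Let $Y\geq2$ and $\rho\geq1$. Let $r$ be a positive integer and let $B_1\in V(\ZZ)$, with
\begin{equation}\label{eq:rho}
r\leq\rho\quad\text{and}\quad|B_1|\leq\rho Y.
\end{equation}
For a smooth function $\omega$ supported in the cube $|U|\leq1$ of $V(\RR)$, and for $\bal\in\TT^k$, we put
$$
S(\bal)=Y^{-N}\sum_{U\in V(\ZZ)}\omega(U/Y)\,e\big(\bal\cdot\bc(B_1+rU)\big).
$$
Implied constants may now also depend on bounds for $\omega$ and its derivatives, but not on $Y$, $\rho$, $r$ or $B_1$. The major arcs of level $L\geq 1$ are
$$
\mathfrak M(L)=\bigcup_{1\leq q\leq L}\left\{\bal\in\TT^k:\|q\alpha_j\|\leq LY^{-j}\text{ for }1\leq j\leq k\right\}.
$$
They have measure $O(L^{k+1}Y^{-K})$.

\begin{prop}\label{p:weyl}
There is a constant $C\geq 1$, depending only on $n$, such that the following holds. Let $1\leq Q\leq Y^{1/2}$ and put $L(Q)=C(Q^2\rho)^{k^2}$. If $\bal\notin\mathfrak M(L(Q))$, then
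$$
S(\bal)\ll Q^{-(n-k)/4}.
$$
\end{prop}

\begin{proof}
Lift $\bal$ to $\RR^k$ and define a linear functional on polynomials by
$$
\ell\Big(\sum_{j=0}^n u_jx^{n-j}\Big)=\sum_{j=1}^k\alpha_ju_j,
$$
so that $\bal\cdot\bc(B)=\ell(f_B)$. We call an integer $n\times m$ matrix $H$ \emph{admissible} if $|H|\leq5Q$ and $\det(H^\tp AH)\neq0$. To such a matrix we attach the symmetric bilinear form
$$
\Psi_{B,H}(\xi,\eta)=2r^{m+1}\ell\big(D_B(H,\xi;H,\eta)\big).
$$
It follows from \eqref{eq:d3} that
\begin{equation}\label{eq:shift}
\Psi_{B+rh\circ\xi,H}(h,\eta)=\Psi_{B,H}(h,\eta)+\Psi_{B,(H,h)}(\xi,\eta).
\end{equation}
Put $P=Y/Q$ and $\delta_m=Q^{2m-2}Y^{-m}$, and observe that $P\geq Q$ and $P\delta_m\leq1$ for all $m\geq1$. We write
$$
\EE_m\phi(B)=Y^{-N}\sum_{|U|\leq10mY}\phi(B_1+rU),\qquad
p_m(H)=P^{-n}\,\EE_m\,\cN(\Psi_{B,H};P,\delta_m).
$$

\medskip\noindent\emph{Differencing.}
The matrix $H_1=(e_0)$ is admissible, and we claim that
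\begin{equation}\label{eq:start}
|S(\bal)|^2\ll p_1(H_1).
\end{equation}
Write $U=U'+e_0\circ\xi$, where $\xi_0=0$ and the middle row of $U'$ vanishes off the diagonal. Put $B=B_1+rU'$. By \eqref{eq:d2}, the phase is a quadratic polynomial in $\xi\in\ZZ^{n-1}$, with quadratic part $-\frac12\Psi_{B,H_1}(\xi,\xi)$. We square the sum over $\xi$ and apply Poisson summation to the resulting linear sums. This bounds its squared modulus by
$$
\ll Y^{n-1}\sum_{\substack{|\xi|\leq2Y\\\xi_0=0}}\Big(1+Y\max_{i\neq0}\|\Psi_{B,H_1}(\xi,e_i)\|\Big)^{-n}.
$$
The vector $e_0$ lies in the kernel of $\Psi_{B,H_1}$, so that we may restore the variable $\xi_0$ at the cost of dividing by $Y$. On cutting $\TT^{n-1}$ into cubes of side about $1/Y$ and using Lemma \ref{l:dav}(i) with $\Lambda=2Q$ for each, we find that the last display is
$$
\ll Y^{2(n-1)}P^{-n}\cN(\Psi_{B,H_1};P,\delta_1).
$$
The form $\Psi_{B,H_1}$ does not depend on the middle row of $B$. Hence \eqref{eq:start} follows from Cauchy's inequality in $U'$.

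\medskip\noindent\emph{Lowering the degree.}
Let $1\leq m<k$ and suppose that we are given an admissible matrix $H=H_m$ with $m$ columns. Lemma \ref{l:dav}(ii), with $\vartheta=Q^2/Y$, yields
$$
P^{-n}\cN(\Psi_{B,H};P,\delta_m)\ll Q^{-n}\cN(\Psi_{B,H};Q,\delta_{m+1}).
$$
Let $\mathscr S$ be the set of vectors counted on the right, and consider the quadratic form
$$
q_H(h)=\det\big((H,h)^\tp A(H,h)\big).
$$
This has rank $n-m$, since $H$ is admissible. If $q_H$ vanishes on $\mathscr S+\mathscr S$, then $\mathscr S$ spans a totally isotropic subspace for $q_H$, and so $\#\mathscr S\ll Q^{(n+m)/2}$. Otherwise we choose $h'\in\mathscr S+\mathscr S$ with $q_H(h')\neq0$. For each $h\in\mathscr S$, the form $q_H$ is then non-zero at one of $h$, $h+h'$ and $h+2h'$. In either case,
$$
\#\mathscr S\ll Q^{(n+m)/2}+\sum_h\chi_h(B),
$$
where $h$ runs over the vectors for which $(H,h)$ is admissible, and $\chi_h$ is the characteristic function of the conditions
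$$
\|\Psi_{B,H}(h,e_i)\|\leq5\delta_{m+1}\quad\text{for all }i.
$$
There are $O(Q^n)$ such vectors. Let $h_{m+1}$ be one that maximises $\EE_m\chi_h(B)$, let $\pi_{m+1}$ be the maximum, and put $H_{m+1}=(H_m,h_{m+1})$. We have shown that
$$
p_m(H_m)\ll Q^{-(n-k)/2}+\pi_{m+1}.
$$
Now take $h=h_{m+1}$. If $|\xi|<P$ then $|h\circ\xi|\leq10Y$, whence
$$
\pi_{m+1}\ll P^{-n}\,\EE_{m+1}\sum_{|\xi|<P}\chi_h(B+rh\circ\xi)\ll p_{m+1}(H_{m+1}),
$$
by \eqref{eq:shift} and Lemma \ref{l:dav}(i).

Starting from \eqref{eq:start}, we obtain admissible matrices $H_1,\dots,H_k$ such that
$$
|S(\bal)|^2\ll Q^{-(n-k)/2}+\pi_m\quad\text{for }2\leq m\leq k.
$$
We may therefore assume that every $\pi_m$ is positive. Taking the combination of the conditions defining $\chi_{h_m}$ that replaces $e_i$ by $h_m$, we find $B^{(m)}\in V(\ZZ)$ with $|B^{(m)}|\ll\rho Y$, such that
\begin{equation}\label{eq:approx}
\big\|2r^m\ell\big(D_{B^{(m)}}(H_m;H_m)\big)\big\|\ll Q\delta_m\leq Q^{2m}Y^{-m}.
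\end{equation}
We may assume the same for $m=1$. Indeed, \eqref{eq:d1} shows that the phase is linear in $U_{00}$, with coefficient $-r\ell(D_B(e_0;e_0))$. If this were always at distance more than $Q/Y$ from the integers, then Poisson summation in $U_{00}$ would give $S(\bal)\ll Q^{-n}$.

\medskip\noindent\emph{Rational approximation.}
Let $\Theta$ be a sufficiently large constant multiple of $(Q^2\rho)^k$. In view of \eqref{eq:rho} and our description of the coefficients of $D_B$, the inequalities \eqref{eq:approx} read
$$
\Big\|\sum_{j=m}^ku_{m,j}\alpha_j\Big\|\leq\Theta Y^{-m}\quad(1\leq m\leq k),
$$
for integers satisfying $|u_{m,j}|\leq\Theta Y^{j-m}$ and $u_{m,m}\neq0$. Put $q_m=|u_{m,m}\cdots u_{k,k}|$ and $q_{k+1}=1$. Then
$$
\|q_m\alpha_m\|\leq q_{m+1}\Theta Y^{-m}+\sum_{j>m}|u_{m,j}|\frac{q_{m+1}}{q_j}\|q_j\alpha_j\|.
$$
Since $q_{m+1}/q_j\leq\Theta^{j-m-1}$, descending induction gives $\|q_m\alpha_m\|\ll\Theta^{k-m+1}Y^{-m}$. Thus $q_1\leq\Theta^k$ and $\|q_1\alpha_m\|\ll\Theta^kY^{-m}$ for every $m$. This places $\bal$ in $\mathfrak M(L(Q))$ if $C$ is large enough, contrary to hypothesis.
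\end{proof}

\subsection{A mean value estimate}

\begin{lemma}\label{l:mean}
For $1\leq Q\leq Y^{1/2}$ we have
$$
\int_{\TT^k\setminus\mathfrak M(L(Q))}|S(\bal)|\d\bal\ll\rho^\kappa Y^{-K}Q^{-1/4}
\quad\text{and}\quad
\int_{\TT^k}|S(\bal)|\d\bal\ll\rho^\kappa Y^{-K}.
$$
\end{lemma}

\begin{proof}
The set $\mathfrak M(L(Q))$ has measure $O(Q^{2\kappa}\rho^\kappa Y^{-K})$, while $(n-k)/4\geq2\kappa+1/4$. Let $Q'$ run through the numbers $Q,2Q,4Q,\dots$ that do not exceed $Y^{1/2}$. By Proposition \ref{p:weyl}, the set $\mathfrak M(L(2Q'))\setminus\mathfrak M(L(Q'))$ contributes $O(\rho^\kappa Y^{-K}Q'^{-1/4})$. On the remaining set we have $S(\bal)\ll Y^{-\kappa-1/8}\leq Y^{-K}Q^{-1/4}$. This proves the first bound. The second follows on taking $Q=1$ and estimating trivially on $\mathfrak M(L(1))$.
\end{proof}

We apply this with $2Y$ in place of $Y$, and with a weight $\omega\geq0$ that is at least $1$ for $|U|\leq1/2$. Orthogonality then gives the following upper bound.

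\begin{corollary}\label{c:upper}
Let $Y\geq1$ and assume \eqref{eq:rho}. Then, uniformly in $\ba\in\ZZ^k$,
$$
\#\{U\in V(\ZZ):|U|\leq Y,\ \bc(B_1+rU)=\ba\}\ll\rho^\kappa Y^{N-K}.
$$
\end{corollary}

\subsection{Deduction of Theorem \ref{t:HL}}
Let $\omega$, $B_1$ and $r$ be as in the theorem, and allow implied constants to depend on them. Give $V(\widehat\ZZ)$ its Haar probability measure. For $\bth\in(\QQ/\ZZ)^k$ and $\bbe\in\RR^k$, put
$$
S_0(\bth)=\int_{B_1+rV(\widehat\ZZ)}e(\bth\cdot\bc(B))\d B,\qquad
S_\infty(\bbe)=\int_{V(\RR)}\omega(B)e(\bbe\cdot\bc(B))\d B.
$$
The singular series and singular integral are
\begin{equation}\label{eq:SI}
\mathfrak S(\ba)=\sum_{\bth}S_0(\bth)e(-\bth\cdot\ba),\qquad
\mathfrak I(\mathbf b)=\int_{\RR^k}S_\infty(\bbe)e(-\bbe\cdot\mathbf b)\d\bbe.
\end{equation}
The sum in the theorem is $X^N\int_{\TT^k}S^*(\bal)e(-\bal\cdot\ba)\d\bal$, where
$$
S^*(\bal)=X^{-N}\sum_{B\in B_1+rV(\ZZ)}\omega(B/X)e(\bal\cdot\bc(B)).
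$$
Up to a constant factor, this is a sum $S(\bal)$ in which $\rho=r$ and $Y$ is a large fixed multiple of $X$. Its weight has derivatives that are bounded independently of $X$.

Fix $Q\geq1$. For large $X$, the map $(\bth,\bbe)\mapsto\bth+(\beta_jX^{-j})_j$ identifies $\mathfrak M(L(Q))$ with a compact set $\mathscr K_Q\subset(\QQ/\ZZ)^k\times\RR^k$ that is independent of $X$. Here $\QQ/\ZZ$ has the discrete topology, and the sets $\mathscr K_Q$ exhaust the whole space as $Q\to\infty$. Breaking into residue classes and passing to the limit in a Riemann sum, we see that $S^*(\bal)\to S_0(\bth)S_\infty(\bbe)$ as $X\to\infty$, uniformly on $\mathscr K_Q$.

By the second part of Lemma \ref{l:mean}, the integral of $|S_0S_\infty|$ over $\mathscr K_Q$ is therefore bounded independently of $Q$. Since $S_0(\mathbf 0)\neq0$ and $\omega$ is arbitrary, both expressions in \eqref{eq:SI} converge absolutely. By the first part of the lemma, the complement of $\mathfrak M(L(Q))$ contributes $O(X^{N-K}Q^{-1/4})$. None of these estimates involves $\ba$, and the theorem follows on letting first $X$ and then $Q$ tend to infinity. \qed

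\subsection{Equidistribution}
We consider a sequence of pairs $(X,\ba)$, with $X\to\infty$, $\ba\in\ZZ^k$ and $a_1=0$, such that
\begin{equation}\label{eq:seq}
(a_jX^{-j})_j\to\ba_\infty\text{ in }\RR^k\quad\text{and}\quad\ba\to\ba_p\text{ in }\ZZ_p^k\text{ for every }p.
\end{equation}
Let $\mu_X$ be the measure on $V(\RR)\times V(\widehat\ZZ)$ which places mass $X^{K-N}$ at $(B/X,B)$, for each $B\in V(\ZZ)$ with $\bc(B)=\ba$.

\begin{prop}\label{p:equi}
The measures $\mu_X$ converge vaguely to a product $\nu=\prod_v\nu_v$, where $\sum_p|\nu_p(V(\ZZ_p))-1|<\infty$. Each $\nu_v$ is supported on the fibre $\bc=\ba_v$ and agrees with $\lambda_v$ away from $\Sigma$. Moreover, for each place $v$, the set on which $\Delta(B_v)=0$ is null for $\nu$.
\end{prop}

\begin{proof}
Let $\phi$ be a smooth compactly supported function on $V(\RR)$, or a locally constant function on $V(\ZZ_p)$. The absolute convergence in \eqref{eq:SI} shows that the push-forward of $\phi\d B$ along $\bc$ has an integrable Fourier transform. Hence it has a continuous density. The value of this density at $\ba_v$ is a positive linear functional of $\phi$, and so it defines a Radon measure $\nu_v$ supported on $\bc=\ba_v$. The implicit function theorem identifies $\nu_v$ with $\lambda_v$ away from $\Sigma$. By Fourier inversion and multiplicativity, the main term in Theorem \ref{t:HL} satisfies
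$$
\mathfrak S(\ba)\,\mathfrak I\big((a_jX^{-j})_j\big)\to\nu_\infty(\omega)\prod_p\nu_p(B_1+rV(\ZZ_p)),
$$
and the product converges absolutely. This proves everything but the last assertion.

By Lemma \ref{l:jac}, it remains to show that the set on which $B_v\in\Sigma$ is null. We may confine $B_\infty$ to a fixed bounded open set. Suppose that $B_v$ is further confined to a ball of small radius $\ve$, where $\ve=p^{-l}$ if $v=p$. We apply Corollary \ref{c:upper} with $Y\asymp\ve X$ and $\rho\asymp1/\ve$, taking $r=1$ if $v=\infty$ and $r=p^l$ if $v=p$. This shows that the resulting open set has $\nu$-measure $O(\ve^{N-K-\kappa})$. A bounded part of $\Sigma(\QQ_v)$ can be covered by $O(\ve^{-\dim\Sigma})$ such balls; for the $p$-adic case, see Serre \cite[Th\'eor\`eme~8]{Serre}. In view of \eqref{eq:Sigma}, we conclude by letting $\ve\to0$.
\end{proof}

\section{Treatment of the cusp}\label{s:cusp}

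Let $X\geq2$ and $1=t_0\leq t_1\leq\dots\leq t_g$, and put $t_{-j}=1/t_j$. Given $\ba\in\ZZ^k$ with $a_1=0$, let $M(X,t)$ be the number of non-distinguished $B\in V(\ZZ)$ such that
$$
\Delta(B)\neq0,\qquad\bc(B)=\ba,\qquad|b_{ij}|\leq Xt_it_j\ \text{ for all }i,j.
$$
This quantity will be integrated against the factor $\delta(t)=\prod_{j=1}^gt_j^{1-2j}$ that arises from the Haar measure on $G(\RR)$.

\begin{prop}\label{p:cusp}
The following hold uniformly in $\ba$.
\begin{enumerate}
\item[(i)] If $t_g\leq X^{1/2}$, then $M(X,t)\ll X^{N-K}t_g^{6\kappa}$.
\item[(ii)] If $t_g>X^{1/2}$, then $\delta(t)M(X,t)\ll X^{N-K-1/4}$.
\item[(iii)] If $t_g>X^g$, then $M(X,t)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), we cover the box by $O(X^N/Y^N)$ cubes of side $Y=X/t_g^2\geq1$. Corollary \ref{c:upper} applies to each of them with $r=1$ and $\rho\ll t_g^4$. Hence $M(X,t)\ll X^{N-K}t_g^{4\kappa+2K}$, which is satisfactory.

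For the other parts we may assume that $M(X,t)>0$. Write $t_j=X^{y_j}$ and $\sigma_j=y_j-y_{j-1}$, so that $\sigma_j=\sigma_{1-j}\geq0$ and
$$
|T_{il}|\leq X^{1+y_i-y_l}.
$$
Suppose, for some $j\geq1$, that $T_{il}=0$ whenever $i<j\leq l$. Then \eqref{eq:T} shows that $T$ is block triangular, and that the blocks indexed by $[-g,-j]$ and $[j,g]$ have the same characteristic polynomial. This would force $\Delta(B)=0$. Thus,
\begin{equation}\label{eq:cross}
\text{for each $1\leq j\leq g$, there exist $i<j\leq l$ with $T_{il}\neq0$.}
\end{equation}
In particular, $\sigma_j\leq1$ for all $j$, which proves (iii). If $\sigma_1>1/2$, then $b_{ij}=0$ for all $i,j<0$ and $B$ is distinguished. We deduce that
$$
\eta:=g-y_g=\sum_{j=1}^g(1-\sigma_j)\geq\frac12.
$$

The number of integer points in the box has the order of
$$
\prod_{i\leq j}\max\{1,X^{1+y_i+y_j}\}=X^N\prod_{j=1}^g\prod_{-j<i\leq j}X^{\max\{0,y_i+y_j-1\}}.
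$$
Multiplying this by $\delta(t)$ gives $X^{N-E}$, where $E=E_1+\dots+E_g$ and
$$
E_j=\sum_{|i|<j}\min\{1,y_j-y_i\}-\max\{0,2y_j-1\}.
$$
The summand indexed by $i$ is at least $\sigma_{i+1}$, so that the sum is at least $2y_j-\sigma_j$. Hence $E_j\geq0$. When $j=g$, each of the $g$ summands with $i\leq0$ is at least $\min\{1,y_g\}$, and the others add up to at least $y_g-y_1$. It follows that
\begin{equation}\label{eq:E}
E\geq\begin{cases}(g-1)y_g&\text{if }y_g\leq1,\\ \eta&\text{if }y_g\geq1.\end{cases}
\end{equation}
In part (ii) we have $y_g>1/2$. If $\eta\geq K+1$, then \eqref{eq:E} yields $E\geq K+1$, and the trivial count suffices.

It remains to consider $1/2\leq\eta<K+1$, in which case $y_g\geq1$ and $E\geq\eta$. Here we shall solve the equations $\bc(B)=\ba$ for $k$ of the entries. The interval $[1,g]$ contains $4k^2$ disjoint runs of $k+1$ consecutive integers. Hence we can find $s\geq1$, with $s+k\leq g$, such that
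$$
\eta_0:=\sum_{j=s}^{s+k}(1-\sigma_j)\leq\frac\eta{4k^2}<\frac12.
$$
Thus $\sigma_j>1/2$ for $s\leq j\leq s+k$. Let $s<j<s+k$. If $i<j\leq l$ and $l-i\geq2$, then $y_l-y_i>1$ and so $T_{il}=0$. By \eqref{eq:cross} we must therefore have $T_{j-1,j}\neq0$.

We now fix all the entries of $B$ apart from
$$
z_m=T_{s+m-1,s}=T_{-s,-s-m+1}\quad(1\leq m\leq k).
$$
Expand $\tr T^j$ as a sum over closed walks of length $j$, in which a step from $i$ to $l$ has weight $T_{il}$. A closed walk of non-zero weight that steps from $s+m-1$ to $s$ has to climb back. By the previous paragraph, it must then use each of the steps $s\to s+1\to\dots\to s+m-1$. Its length is therefore at least $m$, with equality only if it is this one cycle. The same applies to the mirror image under \eqref{eq:T}. Consequently,
$$
\tr T^m=2mz_m\prod_{j=s+1}^{s+m-1}T_{j-1,j}+(\text{terms not involving }z_m,\dots,z_k).
$$
These traces are determined by $\ba$ for $m\leq k$. Hence there is at most one choice for $z_1,\dots,z_k$.

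In the trivial count, $z_m$ contributed a factor $X^{1+y_{s+m-1}-y_s}\geq X^{m-\eta_0}$. Since $k\eta_0\leq\eta/2$, we obtain
$$
\delta(t)M(X,t)\ll X^{N-E-K+k\eta_0}\leq X^{N-K-\eta/2}\leq X^{N-K-1/4},
$$
as required.
\end{proof}

\section{Arithmetic deductions}\label{s:final}

With Propositions \ref{p:equi} and \ref{p:cusp} available, we can run the averaging argument and the mass computation of Bhargava and Gross \cite{BG} on the fibre $\bc=\ba$.

\subsection{Preliminary reductions}
The set $\cF_\ba(X)$ is empty unless $|a_j|\leq X^j$ for all $j$. In the latter case $\#\cF_\ba(X)\sim2^{n-k}X^{N-K}$, uniformly in $\ba$, since at most $n-1$ values of $c_n$ make the discriminant vanish.

Let $d$ be as in Proposition \ref{p:BG}(iii). Replacing each $c_j$ by $d^{2j}c_j$ leaves the curve unchanged and multiplies the height by $d^2$. We make this substitution and relabel $X$ and $\ba$. Let $\cF^*$ be the set of $f\in\cF_\ba(X)$ such that $d^{2j}\mid c_j$ for all $j$. Theorem \ref{t:main} will follow once we show that
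\begin{equation}\label{eq:goal}
\limsup X^{K-N}\sum_{f\in\cF^*}\left(\#\Sel_2(J_f)-1\right)\leq2\cdot2^{n-k}d^{-2(N-K)},
\end{equation}
along any sequence of pairs $(X,\ba)$ with $X\to\infty$, $|a_j|\leq X^j$ and $d^{2j}\mid a_j$. By compactness, it is enough to consider sequences that satisfy \eqref{eq:seq}.

\subsection{Local weights}
The measures $\mu_X$ and $\nu$ are supported on $V_0(\RR)\times V_0(\widehat\ZZ)$, and we define our weights on $V_0$. All of them are taken to vanish where $\Delta=0$.

For $B\in V_0(\QQ_p)$ with $\Delta(B)\neq0$, let
$$
m_p(B)=\#\{\gamma\in G(\ZZ_p)\backslash G(\QQ_p):\gamma\cdot B\in V(\ZZ_p)\}.
$$
This depends only on the $G(\QQ_p)$-orbit of $B$. It is finite and locally constant, since the action is proper. We put $w_p(B)=1/m_p(B)$ if $B\in V_0(\ZZ_p)$ is soluble over $\QQ_p$ and $c_j(B)\in d^{2j}\ZZ_p$ for all $j$, and $w_p(B)=0$ otherwise. Then $0\leq w_p\leq1$. By Proposition \ref{p:BG}(iii), the function $\gamma\mapsto w_p(\gamma\cdot B)$ has integral $\vol(G(\ZZ_p))$ for every soluble $B$ whose invariants satisfy these divisibility conditions. Lemma \ref{l:jac} and \eqref{eq:local} therefore give
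\begin{equation}\label{eq:wp}
\nu_p(w_p)=|\tau|_p\,|2|_p^{-g}\,|d|_p^{2(N-K)}\vol(G(\ZZ_p)).
\end{equation}

At the infinite place, let $W_0\geq0$ be continuous, compactly supported and equal to $1$ on a large ball. The function $W_1(B)=\int_{G(\RR)}W_0(\gamma\cdot B)\d\gamma$ is finite and continuous where $\Delta\neq0$. Proposition \ref{p:BG}(iv) shows that $W_1(B)\gg1$ when $\hgt(B)\leq2$. We put $W(B)=W_0(B)/W_1(B)$ if $B$ is soluble over $\RR$, with $\hgt(B)<2$ and $|c_j(B)|\leq1$ for all $j>k$. Otherwise we put $W(B)=0$. Then $W$ is bounded and has bounded support. Moreover, $\int W(\gamma\cdot B)\d\gamma=1$ for every $B$ that satisfies the stated conditions. Hence, for each $\gamma\in G(\RR)$,
\begin{equation}\label{eq:W}
\int W(\gamma^{-1}\cdot B)\d\nu_\infty(B)=|\tau|\,2^{-g}\,2^{n-k}.
\end{equation}

Finally, let $\chi_p$ be the characteristic function of the set of $B\in V_0(\ZZ_p)$ for which $\Delta(B)\neq0$ and $f_B$ is reducible modulo $p$. The number of monic irreducible polynomials of degree $n$ over $\FF_p$ with $c_1,\dots,c_k$ prescribed is $p^{n-k}/n+O(p^{n/2})$, by Weil's bound (see Hsu \cite{Hsu}). Since $k<n/2$, the calculation leading to \eqref{eq:wp} shows that $\nu_p((1-\chi_p)w_p)\to1/n$ as $p\to\infty$. We also have $\nu_p(V(\ZZ_p))\to1$, whence
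\begin{equation}\label{eq:chi}
\nu_p(\chi_p)\leq1-\frac1{2n}\quad\text{for all large }p.
\end{equation}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $R\geq2$ and let $f\in\cF^*$. By Proposition \ref{p:BG}, there are $\#\Sel_2(J_f)-1$ non-distinguished $G(\QQ)$-orbits with $f_B=f$ that are everywhere locally soluble. Let $B_0$ lie in one of them. Then $m_p(B_0)\geq1$ for all $p$. By \eqref{eq:tam}, the elements of $G(\QQ)$ that carry $B_0$ into $V(\ZZ)$ form $\prod_pm_p(B_0)$ cosets of $G(\ZZ)$. Unfolding, we obtain
$$
\int_\cD\sum_{B\in G(\QQ)\cdot B_0\cap V(\ZZ)}W(\gamma^{-1}\cdot B/X)\prod_{p\leq R}w_p(B)\d\gamma
=\frac{\prod_{p>R}m_p(B_0)}{\#J_f[2](\QQ)}\geq\frac1{\#J_f[2](\QQ)}.
$$
The group $J_f[2](\QQ)$ has order at most $2^{2g}$, and it is trivial unless $f$ is reducible. In the latter case $f$ is reducible modulo every prime. Define
$$
\phi_\gamma\big(B_\infty,(B_p)_p\big)=W(\gamma^{-1}\cdot B_\infty)\Big(\prod_{p\leq R}w_p(B_p)+2^{2g}\prod_{p\leq R}\chi_p(B_p)\Big),
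$$
and let $\mu_X'\leq\mu_X$ be the part of $\mu_X$ that comes from non-distinguished matrices. Then
\begin{equation}\label{eq:unfold}
X^{K-N}\sum_{f\in\cF^*}\left(\#\Sel_2(J_f)-1\right)\leq\int_\cD\mu_X'(\phi_\gamma)\d\gamma.
\end{equation}

We next justify passing to the limit under the integral. By reduction theory, we can choose $\cD$ inside a finite union of sets $\gamma_0\mathscr G$, where $\gamma_0\in G(\QQ)$ and $\mathscr G$ is a Siegel set. Each element of $\mathscr G$ has the form $t\gamma'$, where $\gamma'$ lies in a fixed compact set and $t=\operatorname{diag}(t_{-g},\dots,t_g)$ is as in Section \ref{s:cusp}. The image of Haar measure in the coordinates $t_1,\dots,t_g$ is $O(\delta(t)\prod_j\mathrm dt_j/t_j)$.

Choose an integer $d_0\geq1$ such that $d_0\gamma_0^{-1}\cdot V(\ZZ)\subset V(\ZZ)$ for each $\gamma_0$. The map $B\mapsto d_0\gamma_0^{-1}\cdot B$ preserves the property of being non-distinguished and replaces $a_j$ by $d_0^ja_j$. Since $W$ is bounded and has bounded support, it follows that
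$$
\mu_X'(\phi_\gamma)\ll X^{K-N}M(C_0X,t)\quad\text{for }\gamma=\gamma_0t\gamma',
$$
where $C_0$ is a constant and $M$ is formed with the integers $d_0^ja_j$. By parts (ii) and (iii) of Proposition \ref{p:cusp}, the region $t_g>(C_0X)^{1/2}$ contributes $O(X^{-1/4}(\log X)^g)$ to \eqref{eq:unfold}. On the remaining region the integrand is $O(t_g^{6\kappa})$, by part (i). This majorant does not depend on $X$, and it is integrable because $2g-1>6\kappa$.

For fixed $\gamma$, the function $\phi_\gamma$ is bounded and has compact support. On the support of $\nu$, it is continuous except where $\Delta(B_v)=0$ for some $v$, or $|c_j(B_\infty)|=1$ for some $j>k$. These sets are null, by Proposition \ref{p:equi} and Lemma \ref{l:jac}. Hence $\mu_X(\phi_\gamma)\to\nu(\phi_\gamma)$. Fatou's lemma and \eqref{eq:W} now show that the left hand side of \eqref{eq:goal} is at most
$$
\vol(\cD)\,|\tau|\,2^{-g}\,2^{n-k}\Big(\prod_{p\leq R}\nu_p(w_p)+2^{2g}\prod_{p\leq R}\nu_p(\chi_p)\Big)\prod_{p>R}\nu_p(V(\ZZ_p)).
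$$
Let $R\to\infty$. The last product tends to $1$, and the product involving $\chi_p$ tends to $0$ by \eqref{eq:chi}. On inserting \eqref{eq:wp} and using the product formula, we are left with
$$
2^{n-k}d^{-2(N-K)}\vol(\cD)\prod_p\vol(G(\ZZ_p)).
$$
In view of \eqref{eq:tam}, this establishes \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
The first claim follows on summing Theorem \ref{t:main} over $(a_2,\dots,a_k)\in\mathscr A$. If $J_f(\QQ)$ has rank $s$, then $2s\leq2^s\leq\#\Sel_2(J_f)$, which gives the second. Finally, $\#\Sel_2(J_f)-1$ has average at most $2$, and it is at least $2^g-1$ whenever $s\geq g$. This gives the third.
\end{proof}

\end{document}
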